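\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{times,microtype,amsmath,amssymb,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Conc}{\mathcal{C}}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Bi-infinite longest chains in every dimension]
{Absence of bi-infinite longest chains \\ and superdiffusivity \\
for Ulam's problem in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the longest increasing chains of a Poisson point process in
$\R^d$. For $d=2$ this is the model behind the Hammersley process and the
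bottom row of the Robinson--Schensted correspondence. We prove that in every
dimension $d\geq 2$ there is almost surely no doubly infinite chain all of
whose finite pieces are longest. This answers Furstenberg's bigeodesic
question for this model. We also prove that longest chains are superdiffusive
in every dimension and that the scaling relation $\chi=2\xi-1$ holds. None of
these results assumes an unproved hypothesis.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Notations}

The dimension $d\geq2$ is fixed. For $x,y\in\R^d$ the inequalities $x\leq y$
and $x<y$ are meant in every coordinate. We write $(x,y]=\{z:x<z\leq y\}$,
$(x,y)=\{z:x<z<y\}$ and $\one=(1,\dots,1)$. The \emph{time} and the
\emph{transversal part} of a point $x$ are
\[ \tau(x)=\frac{x_1+\cdots+x_d}{d},\qquad x^\perp=x-\tau(x)\one. \]
For $v\geq0$ we put $\rho(v)=(v_1\cdots v_d)^{1/d}$. The letters $c,C$ denote
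positive constants which may change from line to line. For nonzero $v\geq 0$,
\begin{equation}\label{eq:curv}
c\,\frac{|v^\perp|^2}{\tau(v)}\leq \tau(v)-\rho(v)\leq
C\,\frac{|v^\perp|^2}{\tau(v)}.
\end{equation}
Indeed, by homogeneity we may work on the simplex $\tau(v)=1$. There the
middle term vanishes only at $\one$, where its Hessian is positive definite.

Events indexed by a large parameter $t$ hold \emph{with overwhelming
probability} if their complements have probability $O(t^{-M})$ for every $M$.

\subsection{Longest chains, Ulam's problem}

Let $\Pi$ be the Poisson point process of unit intensity in $\R^d$. A
\emph{chain} is a set which is totally ordered by $<$. For $x\leq y$ let
$L(x,y)$ be the largest size of a chain in $\Pi\cap(x,y]$, and let
$L_t=L(0,t\one)$. For $d=2$ the variable $L_t$ is the length of the longest
increasing subsequence of a uniformly random permutation of Poisson size.

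Chains can be concatenated, so
\begin{equation}\label{eq:super}
L(x,y)\geq L(x,z)+L(z,y)\qquad\text{for }x\leq z\leq y.
\end{equation}
The order and the law of $\Pi$ are preserved by translations and by positive
diagonal matrices of determinant one, which we call \emph{boosts}. Hence
\begin{equation}\label{eq:law}
L(x,y)\overset{d}{=}L_{\rho(y-x)}.
\end{equation}

Ulam's constant $\mu=\lim_t \E L_t/t=\sup_t \E L_t/t$ is positive and finite
\cite{BW88}. We define
\begin{align*}
\chi&=\inf\big\{a>0:\ |L_t-\mu t|\leq t^a
 \text{ with overwhelming probability}\big\},\\
\xi&=\frac{1+\chi}{2}.
\end{align*}
Bollob\'as and Brightwell \cite{BB92} proved that for every $a>\frac12$ we
have $\mu t-\E L_t=O(t^a)$, and that $|L_t-\E L_t|\leq t^a$ with overwhelming
probability. Thus
\[ \chi\leq\tfrac12,\qquad \xi\leq\tfrac34. \]

\subsection{Geodesics and bigeodesics}

A \emph{geodesic} from $x$ to $y$ is a broken line which starts at $x$, visits
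the points of a longest chain in $\Pi\cap(x,y]$, and ends at $y$. We
parametrize it by time, so that $\tau(\gamma(t))=t$. By \eqref{eq:super} every
subarc of a geodesic is a geodesic. Geodesics need not be unique.

A point $z\in\R^d$ is \emph{between} $x$ and $y$ if $x\leq z\leq y$ and
\eqref{eq:super} is an equality. Every point of a geodesic is between its
ends. A point of $\Pi$ is \emph{essential} for the pair $x,y$ if it belongs to
every longest chain in $\Pi\cap(x,y]$.

A \emph{bigeodesic} is a doubly infinite chain $\cdots<z_{-1}<z_0<z_1<\cdots$
in $\Pi$ such that
\[ L(z_i,z_j)=j-i\qquad\text{for all } i<j. \]

\subsection{The main result: there are no bigeodesics}

\begin{theorem}\label{thm:main}
For every $d\geq2$, almost surely $\Pi$ contains no bigeodesic.
\end{theorem}

We prove this in Section~\ref{sec:proof-main}. The theorem excludes all
bigeodesics simultaneously. It makes no assumption on their directions, and it
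covers chains which approach the boundary of the positive orthant.

The question whether a random geometry has bigeodesics goes back to
Furstenberg, see \cite{Kes86} and \cite[Section~4.5]{ADH17}. Nontrivial
bigeodesics were excluded in the exactly solvable planar model with exponential
weights by Basu, Hoffman and Sly \cite{BHS22} and by Bal\'azs, Busani and
Sepp\"al\"ainen \cite{BBS20}. The recent preprint \cite{OAI26} treats planar
first-passage percolation. For $d\geq 3$ the strongest published result we
know of is the conditional theorem of Alexander, which we discuss in
Section~\ref{sec:alexander}.

\subsection{Superdiffusivity and the scaling relation}

Let $D_t$ be the largest value of $|z^\perp|$ over the points $z$ of all longest
chains in $\Pi\cap(0,t\one]$.

\begin{theorem}\label{thm:exponents}
For every $d\geq2$ we have $\xi>\frac12$. Moreover:
\begin{enumerate}[label=(\alph*)]
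\item for every $\varepsilon>0$,
\[ \lim_{t\to\infty}\PP\big(D_t\leq t^{\xi+\varepsilon}\big)=1,\qquad
\liminf_{t\to\infty}\PP\big(D_t\leq t^{\xi-\varepsilon}\big)=0; \]
\item $\displaystyle\limsup_{t\to\infty}\frac{\log\Var L_t}{2\log t}=\chi$.
\end{enumerate}
\end{theorem}

The proof is in Section~\ref{sec:proof-exponents}. By (a), $\xi$ is the usual
wandering exponent, namely the infimum of those $a$ for which
$\PP(D_t\leq t^a)\to1$. By (b), $\chi$ is the variance exponent. These two
exponents therefore satisfy the Kardar--Parisi--Zhang relation $\chi=2\xi-1$,
and there is no dimension in which longest chains are diffusive.

For $d=2$ it is known that $\chi=\frac13$ and $\xi=\frac23$
\cite{BDJ99,Joh00}. In first-passage percolation Licea, Newman and Piza
\cite{LNP96} proved, for suitable versions of the wandering exponent, the lower
bounds $\frac12$ in all dimensions and $\frac35$ in the plane. The scaling
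relation was proved for that model in \cite{Cha13,AD14} under the assumption
that the exponents exist in a strong sense.

\subsection{Points which lie deep inside longest chains}

We call $p\in\Pi$ \emph{$n$-deep} if it is essential for some pair $x,y$ with
\[ \rho(p-x)=\rho(y-p)=n,\qquad x,y\in p+[-n^{d+1},n^{d+1}]^d. \]
The second condition is very weak and only rules out extremely thin boxes.
Theorem~\ref{thm:main} will follow from the next estimate, which is proved in
Section~\ref{sec:proof-deep}.

\begin{theorem}\label{thm:deep}
For every $d\geq2$,
\[ \liminf_{n\to\infty}
\frac{\log\PP\big([0,1]^d\text{ contains an $n$-deep point}\big)}{\log n}
\leq-(d-1)\chi<0. \]
\end{theorem}

For $d=2$ this gives the exponent $\frac13$, as in \cite{BHS22}.

\subsection{The idea behind the proof: doing without Hammersley's assumption
$\alpha$}

\subsubsection{The planar case}

Hammersley's \emph{assumption $\alpha$} \cite{Ham72} says that for $d=2$ the
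jumps of $L(0,\cdot)$ along a horizontal line look locally like a Poisson
process. Aldous and Diaconis \cite{AD95} proved it. Marciniak, Ma\'slanka and
\'Sniady \cite{MMS20} extended it to any fixed number of rows of the
Robinson--Schensted tableaux, and asked on which scale this local picture gives
way to the global fluctuations. An explicit local equilibrium of this kind is
what yields the planar exponents in \cite{CG06} and the absence of bigeodesics
in \cite{BBS20}.

For $d\geq3$ no explicit equilibrium is known, there is no counterpart of the
Plancherel growth process, and geodesics can pass each other without meeting.
We therefore need another way to reach these conclusions.

\subsubsection{The idea of the proof}

We first show that, for suitable $n$, the geodesics of duration $n$ whose ends
vary by $n^\xi$ can be rerouted through $n^{o(1)}$ \emph{bottlenecks}. Each such
geodesic contains a piece which is longer than a point-to-point chain is likely
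to be. The inequality for disjoint occurrence limits the number of almost
disjoint pieces of this kind.

It follows that the deep points which belong to one cone of directions, of
aperture $n^{\xi-1}$, have density about $n^{-(d-1)\xi}$ or less. There are
about $n^{(d-1)(1-\xi)}$ cones, and boosts make them all equivalent. The total
density is thus at most about $n^{-(d-1)\chi}$. This is the heuristic count
described in \cite[Section~4.5]{ADH17}.

The count is useful only if $\chi>0$. The published lower bounds on
fluctuations known to us, such as \cite{NP95,Nak18,Elb24}, are either planar or
not polynomial, so we include a proof. We add points to a longest chain and ask
how much probability this costs. If the place of the addition can be
recognized afterwards, the freedom to choose that place lowers the cost. If it
cannot, we splice two configurations and obtain many chains which are optimal
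before some point and after it. There are only polynomially many such chains,
so the second case occurs on few scales.

The gain from the choice of a place was suggested by the Derrida--Retaux model
\cite{DR14} and by the work of Junk and Lacoin on directed polymers
\cite{JL24}.

\subsection{The link with the work of Alexander}\label{sec:alexander}

Alexander \cite{Ale23} proved that first-passage percolation has no bigeodesics
in any dimension, provided that several unverified hypotheses hold. The limit
shape must be curved, the standard deviation of the passage time must grow
regularly like a positive power, and the passage time must have exponential
tails on the scale of its standard deviation. The plan of finding unusually
fast pieces of geodesics and showing that they cannot be crowded is his.

In our model the curvature is given by \eqref{eq:curv}. We do not verify the
other hypotheses. Instead we show that a much weaker property suffices, and
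that it always holds along a sequence of scales (Proposition~\ref{prop:good}).
Its proof is a bootstrap related to that of Ganguly and Hegde \cite{GH23}.

\subsection{Possible generalizations}

We do not prove that the lower and upper limits in
Theorems~\ref{thm:exponents} and~\ref{thm:deep} are limits. Our argument also
does not cover lattice models, because it uses boosts to give all directions
the same exponent.

\begin{problem}
Prove the analogue of Theorem~\ref{thm:main} for first-passage percolation on
$\Z^d$, $d\geq3$, with continuous weights.
\end{problem}

\section{Estimates for the upper shadows}

The goal of this section is the following ingredient.

\begin{proposition}\label{prop:chi}
For every $d\geq2$ we have $\chi>0$.
\end{proposition}

We deduce it in Section~\ref{sec:proof-chi} from a statement about subsets of
the discrete cube.

\subsection{Systems of interval constraints}

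In this section \emph{intervals} are nonempty intervals of integers contained
in $[1,m]$. A \emph{configuration} is a subset $\omega\subseteq[1,m]$. Let
$\pi$ be the law under which each site belongs to $\omega$ independently with
probability $q\in(0,1)$. We use the same letter for its marginals.

Suppose that a real threshold $c_I$ is given for each interval $I$. We call
$\omega$ \emph{admissible on $J$} if $|\omega\cap I|\geq c_I$ for all intervals
$I\subseteq J$. For an interval $W=[a,b]$ we define
\begin{align*}
\F_W&=\{\omega:\ \omega\text{ is admissible on }[1,b]\text{ and on }[a,m]\},\\
\F_W^{\mathrm{full}}&=\{\omega\in\F_W:\ |\omega\cap W|\geq|W|/2\}.
\end{align*}
The family $\F_W$ is closed under adding sites, and it grows when $W$ shrinks.
The \emph{upper shadow} of a family $A$ of configurations is
\[ \partial_W^\ell A=\{\omega\cup S:\ \omega\in A,\
S\subseteq W\setminus\omega,\ |S|=\ell\}. \]
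Note that $\partial_W^\ell\partial_W^\ell A=\partial_W^{2\ell}A$.

\begin{theorem}\label{thm:shadow}
For every $M\geq1$ there are $\beta\in(0,1)$ and $\Lambda>0$ such that for each
sufficiently large $m$ there is an integer $\ell\geq m^\beta$ with the following
property. For all $q\geq m^{-1/50}$, all thresholds and all
$A\subseteq\F_{[1,m]}$,
\begin{equation}\label{eq:shadow}
\pi(A)\leq\Lambda\,\pi\big(\partial_{[1,m]}^\ell A\big)
+m^{-M}\sum_W\pi(\F_W)
+m\sum_{|W|\geq\sqrt m}\pi\big(\F_W^{\mathrm{full}}\big).
\end{equation}
\end{theorem}

The proof, in Section~\ref{sec:proof-shadow}, uses three inequalities for the
quantity
\[ U(W,\ell,\kappa)=\max\big\{\pi(A):\ A\subseteq\F_W,\
\pi(\partial_W^\ell A)\leq2^{-\kappa}\pi(A)\big\}, \]
which is weakly decreasing in $\kappa$.

\subsection{Changing the number of added sites}

\begin{lemma}\label{lem:halve}
For $\kappa\geq0$ we have $U(W,\ell,\kappa)\geq2^{-\kappa}\,U(W,2\ell,2\kappa)$.
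\end{lemma}

\begin{proof}
Let $A$ attain $U(W,2\ell,2\kappa)$ and put $B=\partial_W^\ell A\subseteq\F_W$.
If $\pi(B)\leq2^{-\kappa}\pi(A)$, we use the family $A$. Otherwise
$\pi(\partial_W^\ell B)\leq2^{-2\kappa}\pi(A)\leq2^{-\kappa}\pi(B)$, and we use
the family $B$.
\end{proof}

For the opposite direction we need Pl\"unnecke's theorem, see \cite{Plu70} and
\cite[Section~6.5]{TV06}. Consider a finite directed graph with layers
$V_0\neq\emptyset$, $V_1$, $V_2$, whose edges lead from one layer to the next.
It is \emph{commutative} if both it and its reversal have the following
property: whenever $u\to v$ and $v\to w_i$ for distinct $w_1,\dots,w_r$, there
are distinct $v_1,\dots,v_r$ with $u\to v_i\to w_i$. The theorem states that in
a commutative graph there is a nonempty $Y\subseteq V_0$ from which at most
$(|V_1|/|V_0|)^2\,|Y|$ vertices of $V_2$ can be reached.

\begin{lemma}\label{lem:double}
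We have $U(W,2\ell,2\kappa-2)\geq\frac12\,U(W,\ell,\kappa)$.
\end{lemma}

\begin{proof}
Let $A$ attain $U(W,\ell,\kappa)$. Let $Z\subseteq A$ be maximal subject to
\begin{equation}\label{eq:maximal}
\pi(\partial_W^{2\ell}Z)\leq2^{2-2\kappa}\pi(Z),
\end{equation}
and suppose that $\pi(Z)<\pi(A)/2$. Then $B=A\setminus Z$ satisfies
$\pi(\partial_W^\ell B)\leq2^{1-\kappa}\pi(B)$. Split $B$ according to the
cardinality $|\omega|$. The parts have disjoint shadows, so some nonempty part
$V_0$ satisfies the same inequality.

Put $V_1=\partial_W^\ell V_0$ and $V_2=\partial_W^{2\ell}V_0$, and draw an edge
for each addition of $\ell$ sites of $W$. This graph is commutative. For
$u\to v\to w_i$ take $v_i=u\cup(w_i\setminus v)$, and for $u_i\to v\to w$ take
$v_i=u_i\cup(w\setminus v)$.

The measure $\pi$ is constant on each layer, and it changes by the same factor
from $V_0$ to $V_1$ as from $V_1$ to $V_2$. Pl\"unnecke's theorem therefore
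gives a nonempty $Y\subseteq V_0$ with
\[ \frac{\pi(\partial_W^{2\ell}Y)}{\pi(Y)}\leq
\left(\frac{\pi(V_1)}{\pi(V_0)}\right)^2\leq2^{2-2\kappa}. \]
Then $Z\cup Y$ satisfies \eqref{eq:maximal}, which contradicts maximality.
\end{proof}

\subsection{What happens when the interval shrinks?}

\begin{lemma}\label{lem:shrink}
Let $W_1,\dots,W_{20}$ be disjoint subintervals of $W$, listed from left to
right. For some $i$ at least one of the following inequalities holds:
\begin{align}
U(W_i,\ell,\kappa+1)&\geq\tfrac12\,U(W,\ell,\kappa),\label{eq:first}\\
U(W_i,\ell,\kappa-8)&\geq2^{\kappa-16}\,U(W,\ell,\kappa).\label{eq:second}
\end{align}
\end{lemma}

\begin{proof}
Let $A$ attain $\alpha=U(W,\ell,\kappa)$. We may assume that $\alpha>0$. For
$\eta\in\partial_W^\ell A$ put $\nu(\eta)=2^{\kappa+1}\pi(\eta)$. The total mass
of $\nu$ is at most $2\alpha$.

\medskip\noindent\emph{Flows.}
For each $i$ we consider flows from $A$ to $\partial_{W_i}^\ell A$ along the
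edges $\omega\to\omega\cup S$, where $S\subseteq W_i\setminus\omega$ and
$|S|=\ell$. At most $\pi(\omega)$ may leave $\omega$, and at most $\nu(\eta)$
may enter $\eta$. By the max-flow min-cut theorem the largest value of such a
flow is
\[ \min_{A'\subseteq A}\Big(\alpha-\pi(A')
+2^{\kappa+1}\pi\big(\partial_{W_i}^\ell A'\big)\Big). \]
If this is less than $\alpha/2$, the minimizing family $A'$ proves
\eqref{eq:first}. So assume that for each $i$ there is a flow of value at least
$\alpha/2$. Let $F_i(\eta,S)$ be its amount on the edge $\eta\setminus S\to\eta$,
and put
\[ h_i(\eta)=\frac{1}{\nu(\eta)}\sum_SF_i(\eta,S)\in[0,1]. \]

\medskip\noindent\emph{Three flows overlap.}
Let $i,j,k$ range over the ten odd indices. We have
$\sum_{i<j<k}h_ih_jh_k\geq\sum_ih_i-2$, because both sides are affine in each
variable and the inequality holds when all variables are $0$ or $1$. The
$\nu$-integral of the right-hand side is at least $5\alpha-4\alpha=\alpha$.
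There are $120$ triples, so we can fix odd $i<j<k$ for which the measure
\[ Q(\eta,S_1,S_2,S_3)=
\frac{F_i(\eta,S_1)\,F_j(\eta,S_2)\,F_k(\eta,S_3)}{\nu(\eta)^2} \]
has total mass at least $2^{-7}\alpha$. Each of the three configurations
$\eta\setminus S_1$, $\eta\setminus S_2$, $\eta\setminus S_3$ belongs to $A$,
and its distribution under $Q$ is bounded from above by $\pi$.

\medskip\noindent\emph{Splicing.}
Let $r=\max W_j$ and $r'=\max W_{j+1}$. For $x\subseteq[1,r]$ we define, with
$y$ ranging over the subsets of $[r+1,m]$,
\[ f(x)=\pi\{y:x\cup y\in A\},\qquad
f^+(x)=\pi\{y:x\cup y\in\partial_W^\ell A\}. \]
Let $B(x)$ be the set of those $y$ for which $x\cup y\in A$ and
\begin{equation}\label{eq:slack}
|(x\cup y)\cap I|\geq c_I+\ell\quad\text{for all intervals $I$ with }
W_j\subseteq I\subseteq[1,r'].
\end{equation}

To a point in the support of $Q$ we associate
\[ x'=\eta\cap[1,r],\qquad x=x'\setminus S_1,\qquad
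y=(\eta\setminus S_3)\cap[r+1,m]. \]
Then $y\in B(x')$. Indeed, $x'\cup y=\eta\setminus S_3$ belongs to $A$ and agrees
with $\eta$ on $[1,r']$, while $\eta\setminus S_2$ is admissible on $[1,r']$.

Call $x'$ \emph{good} if $\pi(B(x'))\geq2^{\kappa-8}f^+(x')$. The bound on the
distribution of $\eta\setminus S_3$ gives
\[ Q(x'\text{ is not good})\leq\sum_{x'\text{ not good}}\pi(x')\,\pi(B(x'))
\leq2^{\kappa-8}\pi(\partial_W^\ell A)\leq2^{-8}\alpha. \]
Let $\mathcal X$ be the set of values of $x$ which occur together with a good
$x'$. For each $x\in\mathcal X$ choose one such partner $x'=\phi(x)$. The bound
on the distribution of $\eta\setminus S_1$ gives
\begin{equation}\label{eq:mass}
\sum_{x\in\mathcal X}\pi(x)f(x)\geq Q(x'\text{ is good})\geq2^{-8}\alpha.
\end{equation}
We claim that the family
\[ A^*=\{x\cup y:\ x\in\mathcal X,\ y\in B(\phi(x))\} \]
proves \eqref{eq:second} for the interval $W_{j+1}$.

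First we check that $A^*\subseteq\F_{W_{j+1}}$. Let $I$ be contained in
$[1,r']$ or in $[\min W_{j+1},m]$.
\begin{itemize}
\item If $I$ misses $W_i$, then $x\cup y$ agrees on $I$ with
$\phi(x)\cup y\in A$.
\item If $I\subseteq[1,r]$, we use the fact that $x$ is the initial part of an
element of $A$.
\item Otherwise $W_j\subseteq I\subseteq[1,r']$, and we use \eqref{eq:slack} for
$\phi(x)\cup y$.
\end{itemize}
In each case $|(x\cup y)\cap I|\geq c_I$.

Next, $\phi(x)$ arises from $x$ by adding $\ell$ sites of $W$, so
$f^+(\phi(x))\geq f(x)$. By goodness and \eqref{eq:mass},
\[ \pi(A^*)\geq2^{\kappa-8}\sum_{x\in\mathcal X}\pi(x)f^+(\phi(x))
\geq2^{\kappa-16}\alpha. \]
Finally, adding $\ell$ sites of $W_{j+1}$ to $y\in B(\phi(x))$ produces a set
$y'$ with $\phi(x)\cup y'\in\partial_W^\ell A$. Hence
\[ \pi\big(\partial_{W_{j+1}}^\ell A^*\big)\leq
\sum_{x\in\mathcal X}\pi(x)f^+(\phi(x))\leq2^{8-\kappa}\pi(A^*).\qedhere \]
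\end{proof}

\subsection{Proof of Theorem~\ref{thm:shadow}}\label{sec:proof-shadow}

\begin{proof}
Fix an integer $k$ with $(k-8)/82\geq11M+2$. Put
\[ N=\lfloor\log_{40}\sqrt m\rfloor,\qquad
\ell_0=2^{\lfloor N/(8k)\rfloor},\qquad\Lambda=2^{2k},\qquad
\beta=\frac1{100k}. \]
For large $m$ we have $2^N\geq m^{1/11}$ and $\ell_0\geq m^\beta$. We prove
\eqref{eq:shadow} with $\ell=\ell_0$. If $\pi(A)$ exceeds the first term on its
right-hand side, then
\[ \pi(A)\leq U_0:=U([1,m],\ell_0,2k). \]
It is therefore enough to bound $U_0$ by one of the other two terms.

Starting from $(W,\ell,\kappa)=([1,m],\ell_0,2k)$ we perform $N$ steps. In each
step we apply Lemma~\ref{lem:shrink} to subintervals of length
$\lfloor|W|/20\rfloor\geq|W|/40$, and pass to the triple on the left-hand side
of an inequality which holds. We then make the following adjustments.
\begin{itemize}
\item If $\kappa=4k$ and $\ell\geq2$, we \emph{halve}: the pair $(\ell,\kappa)$
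becomes $(\ell/2,2k)$. By Lemma~\ref{lem:halve}, $\log_2U$ drops by at
most $2k$.
\item If $\kappa\leq k+8$, we \emph{double}: the pair $(\ell,\kappa)$ becomes
$(2\ell,2k)$. At this moment $\kappa\geq k+1$, so by Lemma~\ref{lem:double},
$\log_2U$ drops by at most~$1$.
\end{itemize}
After the adjustments we always have $|W|\geq\sqrt m$ and $\kappa\geq k+9$, and
$\ell$ is a power of two. Also $\kappa<4k$ unless $\ell=1$.

Let $n_1$ and $n_2$ count the uses of \eqref{eq:first} and \eqref{eq:second},
and let $n_-$ and $n_+$ count the halvings and the doublings. At the start and
after each adjustment $\kappa=2k$. From this value a halving requires at least
$2k$ uses of \eqref{eq:first}, and a doubling requires at least
$(k-8)/8\geq k/16$ uses of \eqref{eq:second}. Together with $\ell\geq1$ this
gives
\[ 2kn_-\leq n_1,\qquad kn_+\leq16n_2,\qquad n_-\leq\frac N{8k}+n_+. \]
Consequently the final triple $(W,\ell,\kappa)$ satisfies
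\begin{align}
\kappa&\geq n_1-8n_2-2kn_-\geq\tfrac34N-41n_2,\label{eq:kappa}\\
U(W,\ell,\kappa)&\geq2^{-n_1+(k-7)n_2-2kn_--n_+}\,U_0
\geq2^{(k-8)n_2-2N}\,U_0.\label{eq:U}
\end{align}

If $n_2\geq N/82$, then \eqref{eq:U} and the choice of $k$ give
$U_0\leq m^{-M}\pi(\F_W)$.

If $n_2<N/82$, then $\kappa\geq N/4\geq4k$ by \eqref{eq:kappa}, so $\ell=1$. Let
$A'$ attain $U(W,1,\kappa)$, and put $A''=A'\setminus\F_W^{\mathrm{full}}$. Each
$\omega\in A''$ has at least $|W|/2$ extensions by one site of $W$, each of
measure at least $q\,\pi(\omega)$. Each extension arises in at most $|W|$ ways.
Thus
\[ \frac q2\,\pi(A'')\leq\pi(\partial_W^1A')\leq m^{-1/44}\pi(A'). \]
For large $m$ this gives $\pi(A'')\leq\pi(A')/2$. By \eqref{eq:U},
\[ U_0\leq2^{2N+1}\pi\big(\F_W^{\mathrm{full}}\big)
\leq m\,\pi\big(\F_W^{\mathrm{full}}\big).\qedhere \]
\end{proof}

\subsection{Proof of Proposition~\ref{prop:chi}}\label{sec:proof-chi}

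\begin{proof}
Let $\beta$ and $\Lambda$ be given by Theorem~\ref{thm:shadow} for $M=2d+2$.
Suppose that $\chi<\beta$, and fix $a\in(\chi,\beta)$.

Let $t$ be large and $q=(\log t)^{-2d}$. Let $\overline\Pi$ be a Poisson process
of intensity $1/q$ in the box $(0,t\one)$. We mark each of its points
independently with probability $q$, and identify the marked points with the
points of $\Pi$ in this box.

Number the points of $\overline\Pi$ in lexicographic order. The $j$-th point,
$j\geq1$, gets the weight $1+2^{-j}$ if it is marked and $2^{-j}$ otherwise.
Distinct sets have distinct weights, so every box has a unique \emph{optimal}
chain, that is, a chain of maximal weight. The optimal chain of $(0,t\one)$ is
maximal with respect to inclusion and has exactly $L_t$ marked points.

\medskip\noindent\emph{The constraints.}
Condition on $\overline\Pi$. Fix an inclusion-maximal chain
$\Gamma=\{z_1<\cdots<z_m\}$ with $m\geq\mu t/2$, and condition also on the marks
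outside $\Gamma$. The set $\omega$ of indices of the marked points of $\Gamma$
has the law $\pi$. Put $z_0=0$ and $z_{m+1}=t\one$.

For $I=[i,j]$ we require that $\{z_i,\dots,z_j\}$ weigh at least as much as
every chain in $(z_{i-1},z_{j+1})$ which avoids $\Gamma$. This requirement has
the form $|\omega\cap I|\geq c_I$. By splitting a competing chain at the points
which it shares with $\Gamma$, we see that $\omega$ is admissible on $[i,j]$ if
and only if $\{z_i,\dots,z_j\}$ is the optimal chain of $(z_{i-1},z_{j+1})$.

We apply \eqref{eq:shadow} to the family
\[ A=\{\omega\in\F_{[1,m]}:\ |\omega|\geq\mu t-t^a\}, \]
sum over $\Gamma$, and take the expectation. The left-hand side becomes
$\PP(L_t\geq\mu t-t^a)$, which tends to $1$. We shall show that the three terms
on the right-hand side tend to $0$.

\medskip\noindent\emph{The first term.}
On the shadow of $A$ the chain $\Gamma$ is still optimal, so these events are
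disjoint for distinct $\Gamma$. The first term is thus at most
$\Lambda\,\PP\big(L_t\geq\mu t-t^a+(\mu t/2)^\beta\big)$, which tends to $0$.

\medskip\noindent\emph{The second term.}
If $\omega\in\F_{[i,j]}$, then $\Gamma$ consists of $z_i$ and the optimal chains
of $(0,z_i)$ and $(z_i,t\one)$. In any realization, a pair $(\Gamma,W)$ with
$\omega\in\F_W$ is therefore determined by the two points $z_i$ and $z_j$. So
the second term is at most $(\mu t/2)^{-M}\,\E|\overline\Pi|^2$, which tends
to $0$.

\medskip\noindent\emph{The third term.}
Call a chain of $\overline\Pi$ \emph{full} if at least half of its points are
marked and the open boxes between its consecutive points contain no point of
$\overline\Pi$. With $R=t^d/q$ we have
\[ \frac1q\int_{[0,t]^d}e^{-v_1\cdots v_d/q}\,dv
=\int_0^{R}e^{-u}\,\frac{\log^{d-1}(R/u)}{(d-1)!}\,du\leq C\log^{d-1}t. \]
By the Mecke formula \cite[Chapter~4]{LP17} the expected number of full chains
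with $w$ points is at most
\[ R\,(C\log^{d-1}t)^w\,2^wq^{w/2}\leq t^{d+1}2^{-w}. \]
Hence with overwhelming probability there is no full chain with at least
$\sqrt{\mu t/2}$ points. By the count used for the second term, the third term
is at most the integral of $|\overline\Pi|^3$ over the complementary event. It
tends to $0$ by the Cauchy--Schwarz inequality.

This contradiction shows that $\chi\geq\beta$.
\end{proof}

\section{Estimates for the geodesics}

The next theorem is the tool from which all the main results follow.

\begin{theorem}\label{thm:bottleneck}
For every $\eta\in(0,1)$ there are $\varepsilon\in(0,\frac1{10})$ and a sequence
of real numbers $n\to\infty$ along which the following holds with overwhelming
probability. There is a set $H\subset\R^d$ with $|H|\leq n^\eta$ such that
whenever
\[ \tau(x)=0,\qquad\tau(y)=n,\qquad
|x^\perp|,|y^\perp|\leq n^{\xi+2\varepsilon}, \]
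some point of $H$ is between $x$ and $y$.
\end{theorem}

We prove it in Section~\ref{sec:proof-bottleneck}, after two preparatory steps.

\subsection{Uniform concentration}

For $\delta>0$ let $\Conc(s,\delta)$ be the event that
\[ |L(x,y)-\mu\rho(y-x)|\leq s^\delta\big(1+\rho(y-x)\big)^\chi \]
for all $x\leq y$ in $[-s^{d+2},s^{d+2}]^d$.

\begin{lemma}
For each $\delta>0$ the event $\Conc(s,\delta)$ holds with overwhelming
probability.
\end{lemma}

\begin{proof}
Consider first a single box, and let $r=\rho(y-x)\leq Cs^{d+2}$. If
$r\geq s^{\delta/2}$, then by \eqref{eq:law} and the definition of $\chi$ the
deviation is at most $r^{\chi+\delta/(2d+4)}\leq Cs^{\delta/2}r^\chi$. If
$r<s^{\delta/2}$, a comparison with $L_{s^{\delta/2}}$ bounds it by
$Cs^{\delta/2}$. Both bounds hold with overwhelming probability, uniformly over
the box.

We apply them to the polynomially many boxes with corners in the grid
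$s^{-d(d+2)}\Z^d$. Any other box lies between two grid boxes, the smaller one
possibly empty, whose volumes differ by at most $1$. Their values of $\rho$
then differ by at most $1$ as well, and monotonicity of $L$ finishes the proof.
\end{proof}

We define the \emph{excess}
\[ X(x,y)=L(x,y)-\mu\tau(y-x). \]
It is superadditive, and it is additive along geodesics. Let $r=\tau(y-x)>0$.
Since $\rho\leq\tau$,
\begin{equation}\label{eq:dom}
X(x,y)\text{ is stochastically dominated by }L_r-\mu r.
\end{equation}
On $\Conc(s,\delta)$ the inequality \eqref{eq:curv} gives
\begin{align}
X(x,y)&\leq-c\,|(y-x)^\perp|^2/r+s^\delta(1+r)^\chi,\label{eq:upper}\\
X(x,y)&\geq-C\,|(y-x)^\perp|^2/r-s^\delta(1+r)^\chi.\label{eq:lower}
\end{align}
If $z$ is between $x$ and $y$, we insert these bounds into
$X(x,y)=X(x,z)+X(z,y)$ and obtain
\begin{equation}\label{eq:wander}
|(z-x)^\perp|\leq C\,|(y-x)^\perp|+Cs^\delta(1+r)^\xi.
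\end{equation}

We will replace random endpoints by points of a grid. Fix a lattice
$\mathbb L$ of full rank in the hyperplane $\{\tau=0\}$, and let $h$ be large.
The \emph{anchors} $x^-$ and $x^+$ of a point $x$ have the times $\tau(x)-h$ and
$\tau(x)+h$. Their common transversal part is a point of $h^\xi\mathbb L$
nearest to $x^\perp$. Since $\xi<1$ we have $x^-\leq x\leq x^+$. Since
$2\xi-1=\chi$, the inequality \eqref{eq:curv} gives
\begin{equation}\label{eq:anchor}
\rho(x-x^-)\geq h-Ch^\chi,\qquad\rho(x^+-x)\geq h-Ch^\chi.
\end{equation}
On $\Conc(s,\delta)$ it follows that
\begin{equation}\label{eq:anchorX}
X(x^-,y^+)\geq X(x,y)-Cs^\delta h^\chi.
\end{equation}

\subsection{Scales on which short chains are not rare}

The exponent $\chi$ was defined through very unlikely events. We now show that
it is also attained by events of substantial probability.

\begin{proposition}\label{prop:good}
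For every $\delta\in(0,\chi)$ there are arbitrarily large $s$ such that
\begin{equation}\label{eq:good}
\PP\big(L_s\leq\mu s-s^{\chi-\delta}\big)\geq s^{-\delta}.
\end{equation}
\end{proposition}

\begin{proof}
We first prove that
\begin{equation}\label{eq:L1}
\limsup_{s\to\infty}\frac{\log\E|L_s-\mu s|}{\log s}\geq\chi.
\end{equation}
If this fails, Markov's inequality gives $\theta\in(0,\chi)$ such that
\begin{equation}\label{eq:contra}
\PP\big(|L_s-\mu s|>s^{\chi-\theta}\big)\leq s^{-\theta}
\qquad\text{for all large }s.
\end{equation}
Put $\zeta=\theta/(10d)$, $\alpha=\zeta\chi/2$ and $\varepsilon=\alpha\chi/4$.
For large $t$ let
\[ k=\lceil t^\alpha\rceil,\qquad s=t/k,\qquad h=t^{1-\zeta}. \]

Let $\gamma$ be a geodesic from $0$ to $t\one$, and put $x_i=\gamma(is)$. On
$\Conc(t,\varepsilon)$ we have $|x_i^\perp|\leq Ct^{\xi+\varepsilon}$ by
\eqref{eq:wander}. For each $0\leq i<k$ the pair $(x_i^-,x_{i+1}^+)$ then
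belongs to a deterministic list of at most $t^{4d\zeta}$ pairs $u\leq v$, whose
times are $is-h$ and $(i+1)s+h$.

Call the index $i$ \emph{exceptional} if $X(u,v)>t^{\chi-\theta}$ for some pair
on its list, or if $X\big(is\one,(i+1)s\one\big)<-t^{\chi-\theta}$. By
\eqref{eq:dom} and \eqref{eq:contra} this has probability at most
$2t^{4d\zeta}s^{-\theta}\leq1/k$. Since $2h<s$, these events are independent
for indices of the same parity. The probability that at least $j$ indices of a
given parity are exceptional is therefore at most $1/j!$. So with overwhelming
probability at most $t^\varepsilon$ indices are exceptional.

We have
\[ \sum_iX\big(is\one,(i+1)s\one\big)\leq L_t-\mu t=\sum_iX(x_i,x_{i+1}). \]
For the exceptional indices we use \eqref{eq:lower} on the left and
\eqref{eq:upper} on the right. For the other indices we use the definition and
\eqref{eq:anchorX}. With overwhelming probability this gives
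\[ |L_t-\mu t|\leq k\big(t^{\chi-\theta}+Ct^\varepsilon h^\chi\big)
+Ct^{2\varepsilon}s^\chi\leq Ct^{\chi-2\varepsilon}. \]
This contradicts the definition of $\chi$ and proves \eqref{eq:L1}.

Now take a large $s$ with $\E|L_s-\mu s|\geq s^{\chi-\delta/3}$, and let $P$ be
the probability in \eqref{eq:good}. Since $\E L_s\leq\mu s$,
\[ \tfrac12s^{\chi-\delta/3}\leq\E(\mu s-L_s)_+
\leq s^{\chi-\delta}+s^{\chi+\delta/3}P+o(1). \]
Hence $P\geq cs^{-2\delta/3}\geq s^{-\delta}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:bottleneck}}\label{sec:proof-bottleneck}

We use the van den Berg--Kesten inequality for Poisson processes \cite{Ber96}
in the following form. Let $\mathcal E$ be an increasing event which depends on
the points in a bounded box. Then the probability that $\Pi$ has $J$ pairwise
disjoint subsets, each of which belongs to $\mathcal E$, is at most
$\PP(\mathcal E)^J$.

\begin{proof}
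Put $\zeta=\eta/(4d)$, $\delta=\zeta\chi/5$ and $\varepsilon=\delta/4$. Note
that $\delta\leq\zeta/10$. Let $s\to\infty$ through the values which satisfy
\eqref{eq:good}, and define
\[ h=s^{1-\zeta},\qquad k=\lceil s^{8\delta}\rceil,\qquad
J=\lceil s^{2\delta}\rceil,\qquad n=k(s-2h). \]
For large $s$ we have $s\leq n\leq s^{1+9\delta}$ and
$n^{2\varepsilon}\leq s^\delta$, and also
\begin{equation}\label{eq:budget}
Js^\delta(1+h)^\chi\leq Cs^{\chi-2\delta}.
\end{equation}
We abbreviate $\Conc=\Conc(s,\delta)$.

\medskip\noindent\emph{Rich pieces.}
Assume that $\Conc$ holds. Let $x,y$ be as in the theorem, and let $\gamma$ be a
geodesic from $x$ to $y$. By \eqref{eq:lower} we have
$X(x,y)\geq-Cs^{2\delta}n^\chi$. We cut $\gamma$ into $k$ pieces of duration
$s-2h$. Since $\chi\leq\frac12$, we have $n^\chi/k\leq s^{\chi-4\delta}$. So at
least one piece, with ends $x'$ and $y'$, satisfies
\begin{equation}\label{eq:rich}
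X(x',y')\geq-C_1s^{\chi-2\delta},
\end{equation}
where $C_1$ is a constant. We call the pieces which satisfy \eqref{eq:rich}
\emph{rich}. The \emph{type} of a piece is the pair of anchors
$(u,v)=\big((x')^-,(y')^+\big)$. Note that $\tau(v-u)=s$.

By \eqref{eq:wander} the geodesic $\gamma$ stays within $Cs^\delta n^\xi$ of the
diagonal. The types therefore belong to a deterministic list of length at most
\begin{equation}\label{eq:types}
Ck\big(s^\delta n^\xi/h^\xi\big)^{2(d-1)}\leq s^{(4d-2)\zeta}.
\end{equation}

\medskip\noindent\emph{Chains with jumps.}
Fix a type $(u,v)$. Let $\mathcal E$ be the event that there are points
\[ u=b_0\leq a_1\leq b_1\leq\cdots\leq a_j\leq b_j\leq a_{j+1}=v \]
with $j\leq2J+2$ and $\tau(b_i-a_i)\leq h$ for $1\leq i\leq j$, such that
\begin{equation}\label{eq:jumps}
\sum_{i=0}^jL(b_i,a_{i+1})+\mu\sum_{i=1}^j\rho(b_i-a_i)
\geq\mu s-\tfrac12s^{\chi-\delta}.
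\end{equation}
Thus a chain may \emph{jump} from $a_i$ to $b_i$, for a reward which does not
depend on $\Pi$. The event $\mathcal E$ is increasing.

On $\Conc$ we can fill each jump with a longest chain. By \eqref{eq:budget} the
total loss is at most $Cs^{\chi-2\delta}$. Hence $\mathcal E\cap\Conc$ implies
$X(u,v)>-s^{\chi-\delta}$. By \eqref{eq:dom} and \eqref{eq:good},
\[ \PP(\mathcal E)\leq1-s^{-\delta}+\PP(\Conc^c)\leq1-\tfrac12s^{-\delta}. \]
The probability that $\Pi$ has $J$ disjoint subsets in $\mathcal E$ is thus at
most $\exp(-s^\delta/2)$. From now on we assume that $\Conc$ holds and that
such subsets exist for no type. By \eqref{eq:types} this has overwhelming
probability.

\medskip\noindent\emph{Few rich pieces are unlinked.}
Call two pieces \emph{linked} if they have two common points whose times differ
by more than $h$. Each piece is linked to itself. We claim that there are no
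$J$ pairwise unlinked rich pieces of the same type $(u,v)$.

Suppose that $\gamma_1,\dots,\gamma_J$ are such pieces. Divide the time interval
$\big(\tau(u)+h,\ \tau(v)-h\big]$ into consecutive left-open, right-closed
\emph{blocks} of length $h$, the last one possibly shorter. The common points of
any two of the pieces meet at most two blocks. In $\gamma_i$ we replace by a
jump each block in which it meets another of the pieces. We also add a jump
from $u$ to its start and a jump from its end to $v$. This makes at most
$2J+2$ jumps.

Let $\Pi_i$ be the set of chain points of $\gamma_i$ in the remaining blocks.
The sets $\Pi_1,\dots,\Pi_J$ are pairwise disjoint. On $\Conc$, replacing a
block by a jump loses at most $s^\delta(1+h)^\chi$. By \eqref{eq:rich},
\eqref{eq:anchor} and \eqref{eq:budget}, the left-hand side of
\eqref{eq:jumps}, evaluated in the configuration $\Pi_i$ alone, is at least
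$\mu s-Cs^{\chi-2\delta}$. So every $\Pi_i$ belongs to $\mathcal E$. This
contradicts our assumption and proves the claim.

\medskip\noindent\emph{The bottlenecks.}
For each type choose a maximal family of pairwise unlinked rich pieces. It has
fewer than $J$ members. Let $H$ be the set of positions of all the chosen pieces
at the endpoints of their blocks. By \eqref{eq:types},
\[ |H|\leq s^{(4d-2)\zeta}\,J\,(s/h+2)\leq s^{4d\zeta}\leq n^\eta. \]

Given $x$ and $y$, take a rich piece of a geodesic from $x$ to $y$. By
maximality it is linked to a chosen piece. So the two pieces share points
$a\leq b$ with $\tau(b-a)>h$. On its way from $a$ to $b$ the chosen piece passes
through some $z\in H$. Then
\[ L(x,y)=L(x,a)+L(a,z)+L(z,b)+L(b,y), \]
and by \eqref{eq:super} the point $z$ is between $x$ and $y$.
\end{proof}

\section{Proofs of the main results}

\subsection{Proof of Theorem~\ref{thm:deep}}\label{sec:proof-deep}

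\begin{proof}
Fix $\eta\in(0,1)$. Let $\varepsilon$ and the sequence of values of $n$ be given
by Theorem~\ref{thm:bottleneck}.

\medskip\noindent\emph{One cone of directions.}
Call $p\in\Pi$ \emph{central} if it is essential for some pair $x,y$ with
\[ |p-x-3n\one|\leq n^{\xi+\varepsilon},\qquad
|y-p-3n\one|\leq n^{\xi+\varepsilon}. \]
The central points form a stationary point process. We claim that its intensity
$\lambda_n$ satisfies
\begin{equation}\label{eq:intensity}
\lambda_n\leq Cn^{2\eta-(d-1)\xi}.
\end{equation}

Translating Theorem~\ref{thm:bottleneck} along the diagonal gives sets $H_-$ and
$H_+$ for the time intervals $[-2n,-n]$ and $[n,2n]$. Assume that these sets
exist and that $\Conc(n,\varepsilon)$ holds. Let $p$ be a central point in the
cylinder
\[ Z=\{z:\ |\tau(z)|\leq n/2,\ |z^\perp|\leq n^\xi\}, \]
and let $\gamma$ be a geodesic joining the corresponding points $x$ and $y$. It
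is defined at all times in $[-2n,2n]$. By \eqref{eq:wander} it stays within
$Cn^{\xi+\varepsilon}\leq n^{\xi+2\varepsilon}$ of the diagonal.

Hence some $z\in H_-$ is between $\gamma(-2n)$ and $\gamma(-n)$, and some
$z'\in H_+$ is between $\gamma(n)$ and $\gamma(2n)$. It follows that
\[ L(x,y)=L(x,z)+L(z,z')+L(z',y). \]
Every longest chain in $(z,z']$ can thus be extended, by points of $(x,z]$ and
$(z',y]$, to a longest chain in $(x,y]$. The extended chain contains $p$, and
$\tau(z)<\tau(p)<\tau(z')$. So $p$ is essential for $z,z'$.

Each such pair $z,z'$ has at most $L(z,z')\leq Cn$ essential points. Therefore,
with overwhelming probability, $Z$ contains at most $Cn^{1+2\eta}$ central
points. Their number never exceeds $|\Pi\cap Z|$, so by the Cauchy--Schwarz
inequality its expectation is also at most $Cn^{1+2\eta}$. The volume of $Z$ is
$cn^{1+(d-1)\xi}$, and \eqref{eq:intensity} follows.

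\medskip\noindent\emph{All directions.}
Assume that $\Conc(n,\varepsilon)$ holds. Let $p\in[0,1]^d$ be $3n$-deep, with
the corresponding pair $x,y$. We write
\[ y-p=3n\,(e^{\theta_1},\dots,e^{\theta_d}),\qquad
p-x=3n\,(e^{\theta_1'},\dots,e^{\theta_d'}), \]
where $\tau(\theta)=\tau(\theta')=0$. The bound on the coordinates of $y-p$
gives $|\theta|\leq C\log n$.

Since $L(x,y)=L(x,p)+L(p,y)$, the number $r=\rho(y-x)$ satisfies
\[ \mu r-n^\varepsilon(1+r)^\chi\leq6\mu n+Cn^{\chi+\varepsilon}. \]
This gives first $r\leq Cn$, and then $r\leq6n+Cn^{\chi+\varepsilon}$. On the
other hand,
\[ r=6n\prod_{i=1}^d\Big(\cosh\frac{\theta_i-\theta_i'}2\Big)^{1/d}. \]
Hence $|\theta-\theta'|\leq Cn^{\xi-1+\varepsilon/2}$.

Let $\vartheta$ be a point of $n^{\xi-1}\mathbb L$ nearest to $\theta$, and let
$B$ be the boost with the diagonal entries $e^{-\vartheta_i}$. Both $B(y-p)$ and
$B(p-x)$ are within $Cn^{\xi+\varepsilon/2}$ of $3n\one$. So for large $n$ the
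point $Bp$ is central for the process $B\Pi$.

The boost $B$ belongs to a deterministic list of length at most
$C(n^{1-\xi}\log n)^{d-1}$. For each fixed $B$ the process $B\Pi$ has the law of
$\Pi$, and $B[0,1]^d$ has volume one. By \eqref{eq:intensity} the probability
that $[0,1]^d$ contains a $3n$-deep point is at most
\[ \PP\big(\Conc(n,\varepsilon)^c\big)+C(n^{1-\xi}\log n)^{d-1}\lambda_n
\leq n^{-(d-1)\chi+2\eta+o(1)}. \]
The number $\eta$ was arbitrary, and $\chi>0$ by Proposition~\ref{prop:chi}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:proof-main}

\begin{proof}
Choose $n_j\to\infty$ along which the probability in Theorem~\ref{thm:deep}
tends to zero. Call a point \emph{infinitely deep} if it is $n_j$-deep for all
large $j$. By Fatou's lemma and translation invariance, $\Pi$ almost surely has
no infinitely deep point. By the Mecke formula the set
\[ \mathcal U=\{p\in\R^d:\ p\text{ is infinitely deep in }\Pi\cup\{p\}\} \]
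almost surely has Lebesgue measure zero. It is now enough to show that if
$(z_i)$ is a bigeodesic, then $\mathcal U$ contains the open box $(z_0,z_1)$.

Fix $p\in(z_0,z_1)$, and let $y$ move along the broken line through
$z_1,z_2,\dots$. All coordinates of $y-p$ are at least
$\kappa=\min_i(z_1-p)_i>0$. One of them tends to infinity, because $\Pi$ is
locally finite. So $\rho(y-p)$ increases continuously to infinity, and for every
large $n$ we can choose $y$ with $\rho(y-p)=n$. Each coordinate of $y-p$ is then
at most $n^d\kappa^{1-d}\leq n^{d+1}$. In the same way we choose $x$ on the
broken line through $z_0,z_{-1},\dots$, with $\rho(p-x)=n$.

The points $z_i$ in $(x,y]$ form a longest chain of $\Pi$ in this box, and $p$
can be added to this chain. Hence every longest chain of $\Pi\cup\{p\}$ in
$(x,y]$ contains $p$. So $p$ is $n$-deep in $\Pi\cup\{p\}$ for all large $n$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:exponents}}\label{sec:proof-exponents}

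\begin{proof}
The inequality $\xi>\frac12$ follows from Proposition~\ref{prop:chi}.

\medskip\noindent\emph{Part (a).}
The first limit follows from \eqref{eq:wander}. For the second we may assume
that $\varepsilon<\frac1{10}$. Let $n$ run through the sequence given by
Theorem~\ref{thm:bottleneck} for $\eta=\varepsilon/2$. For $x$ with $\tau(x)=0$
let $\mathcal N_x$ be the event that every point $z$ between $x$ and $x+n\one$
satisfies $|z^\perp-x|\leq2n^{\xi-\varepsilon}$. Its probability does not depend
on $x$.

When the set $H$ exists, the points $x$ with $|x|\leq n^\xi$ for which
$\mathcal N_x$ holds are covered by $n^\eta$ balls of radius
$2n^{\xi-\varepsilon}$. Averaging over $x$ gives
\[ \PP(\mathcal N_0)\leq Cn^{\eta-(d-1)\varepsilon}+o(1)\longrightarrow0. \]

It remains to show that on $\Conc(n,\varepsilon)$ the inequality
$D_n\leq n^{\xi-\varepsilon}$ implies $\mathcal N_0$. If $z$ is between $0$ and
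$n\one$, then $a\leq z\leq b$ for two consecutive vertices $a,b$ of some
geodesic from $0$ to $n\one$. By \eqref{eq:upper} and \eqref{eq:lower},
\[ 1-\mu\tau(b-a)\geq X(a,b)=X(0,n\one)-X(0,a)-X(b,n\one)
\geq-Cn^{\chi+\varepsilon}. \]
Since $\xi-\chi\geq\frac14$, we get
$|z-a|\leq Cn^{\chi+\varepsilon}\leq n^{\xi-\varepsilon}$. Hence
$|z^\perp|\leq2n^{\xi-\varepsilon}$.

\medskip\noindent\emph{Part (b).}
The variable $L_t$ is at most the number of points in its box. For $a>\chi$ the
Cauchy--Schwarz inequality therefore gives
$\Var L_t\leq\E(L_t-\mu t)^2\leq t^{2a}+o(1)$.

For the lower bound we use the notations of
Section~\ref{sec:proof-bottleneck}. On $\Conc$ a rich piece exists, and by
\eqref{eq:anchorX} its type satisfies $X(u,v)\geq-Cs^{\chi-2\delta}$. There are
at most $s^\eta$ types, so \eqref{eq:dom} yields
\[ \PP\big(L_s\geq\mu s-Cs^{\chi-2\delta}\big)\geq\tfrac12s^{-\eta}. \]
Let $L_s'$ be an independent copy of $L_s$. Applying \eqref{eq:good} to $L_s'$
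we obtain
\[ \Var L_s=\tfrac12\,\E(L_s-L_s')^2\geq c\,s^{2\chi-3\delta-\eta} \]
for arbitrarily large $s$. Here $\delta\leq\eta$, and $\eta>0$ is arbitrary.
\end{proof}

\end{document}
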